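\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Sph}{\mathbb{S}}
\newcommand*{\Hor}{\mathcal{H}}
\newcommand*{\Con}{\mathcal{C}}
\newcommand*{\tM}{\widetilde{M}}
\newcommand*{\tg}{\widetilde{g}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Gluing of vacuum spacetimes and the formulation of\\ strong cosmic censorship}
\author{Claude}
\date{Autonomous unpublished manuscript}

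\begin{document}

\maketitle

\begin{abstract}
We show that a globally hyperbolic vacuum spacetime of dimension $n+1\geq 4$ which extends as a Lorentzian manifold also extends as a causal solution of the vacuum equations. This holds for smooth extensions and, without loss of derivatives, in every Sobolev class $H^s$ with integer $s>n/2+1$. It answers Geroch's question on maximal vacuum spacetimes in the globally hyperbolic case. It also shows that, in these classes, the formulations of strong cosmic censorship with and without field equations are equivalent. We further prove that every smoothly extendible maximal development has uncountably many vacuum extensions which differ in each neighbourhood of one point of the horizon. \\

\emph{Keywords:} strong cosmic censorship, Cauchy horizons, gluing constructions, constraint equations, causality theory \\

\emph{MSC2020:} 83C75 (primary), 83C05, 53C50, 35Q76 (secondary)
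\end{abstract}

\section{Introduction}
The strong cosmic censorship conjecture asserts that the maximal globally hyperbolic development of generic initial data is inextendible. The last word can be read in two ways. As a statement about determinism, it forbids extensions which solve the Einstein equations. As a statement about geometry, it forbids all Lorentzian extensions of a given regularity. The conjecture is motivated by the first reading, while the available proofs establish the second, see the discussion in \cite[Section 2.3]{VdM25} and, for recent results, \cite{CS26, OAI26}. \\

The gap between the two readings is older than the conjecture. In 1970, Geroch \cite{Ger70} raised the question whether a spacetime which is maximal among vacuum solutions has to be maximal among all spacetimes, see also \cite{Man17}. For a maximal development, this asks whether the field equations can be an obstruction at a Cauchy horizon where the metric itself is regular. A companion expectation is that a vacuum extension, once it exists, is never unique, cf.\ again \cite[Section 2.3]{VdM25}. To our knowledge, both matters have been understood only for special horizons. The closest results on the spacetime side are the following:

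\begin{itemize}
\item[(i)] \cite{CI93} constructs non-isometric vacuum extensions of Taub and of polarized Gowdy spacetimes.

\item[(ii)] \cite{CR95} studies extensions of locally homogeneous developments. The extension produced in Proposition 4.5 of that paper need not be vacuum, as the authors point out.

\item[(iii)] \cite{IK13} continues the Kerr metric across a piece of its horizon by stationary vacuum metrics to which the axial symmetry does not extend.

\item[(iv)] \cite{CG98} exhibits a Cauchy horizon in a flat spacetime which has no differentiable open piece. So even for smooth metrics, the general problem cannot be reduced to a smooth part of the horizon.
\end{itemize}

There is a parallel extension problem for solutions of the constraint equations. Here the closest results are:

\begin{itemize}
\item[(i)] \cite{CD03} extends vacuum data across a smooth compact boundary under smallness conditions.

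\item[(ii)] \cite{Czi18} extends small maximal data from the unit ball to $\R^3$ without loss of regularity.

\item[(iii)] \cite{CC23} extends arbitrary smooth vacuum data across a smooth boundary, and realizes data on smooth null hypersurfaces in the interior of vacuum spacetimes.

\item[(iv)] \cite{MT22} solves the constraints near flat data with a solution operator supported in a cone, which gives a new approach to the localized data of \cite{CS16}.
\end{itemize}

We settle both matters without symmetry, analyticity, or any assumption on the horizon. Our gluing step resembles the scheme of Rott \cite{Rot23} for the Lorentzian amalgamation of \cite{BR24}. There, two spaces are glued along an identification which preserves their structure, causal relations are reduced to a single crossing of the seam, and compact causal diamonds control the crossing points \cite[Lemma 3.3, Propositions 5.1 \& 5.4]{Rot23}. We discard the given extension and amalgamate the spacetime with a small vacuum patch. The single crossing shows that the result is causal. It also gives a criterion for inheriting global hyperbolicity, which is how maximality enters our second theorem. Our seam is an open set, so we prove the gluing statements that we need directly. The analytic work lies in producing the patch and the identification. For this we show that every horizon satisfies a cone condition somewhere, which makes the operator of \cite{MT22} applicable. \\

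Section \ref{sec: prelim} lists the results that we quote. Section \ref{sec: horizons} finds a suitable place on the boundary, Section \ref{sec: gluing} builds and attaches the patch, and Section \ref{sec: nonunique} varies it. Extensions of lower regularity, such as $C^2$ or $C^0\cap H^1$, are not covered by our results and are discussed in Section \ref{sec: outlook}. \\

Our two main theorems follow. The dimension is $n+1\geq 4$, and the cosmological constant is arbitrary but fixed.

\begin{thm}[Vacuum extension]
Let $s=\infty$, or let $s>n/2+1$ be an integer. If a globally hyperbolic vacuum spacetime $M$ has an $H^s$-extension, then it has a vacuum $H^s$-extension $X$. Moreover, $X$ can be chosen time-oriented and causal, with $J^-_X(M)=M$ or $J^+_X(M)=M$.
\end{thm}

\begin{thm}[Loss of determinism]
Let $(M,g)$ be a maximal globally hyperbolic vacuum development which has a smooth extension. Then there are a manifold $X\supset M$, a point $q\in\partial M\subseteq X$ and uncountably many smooth causal vacuum metrics on $X$ extending $g$, no two of which are related by an isometry that is defined near $q$ and fixes the points of $M$ in its domain.
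\end{thm}

\section{Preliminaries}\label{sec: prelim}
Manifolds are smooth, connected, Hausdorff, second countable and without boundary. A spacetime is a time-oriented smooth Lorentzian manifold of dimension $n+1\geq4$. A metric is called vacuum if $\Ric(g)=\frac{2\Lambda}{n-1}g$. Causal curves are locally Lipschitz and timelike curves are piecewise smooth. Both are future-directed unless we say otherwise.

On $\R^{n+1}$ we use coordinates $(t,x)=(x^0,\dots,x^n)$ and the Minkowski metric $\eta$. The speed of a vector $v$ is $|dx(v)|/|dt(v)|$, and $B_r\subseteq\R^n$ is the open ball of radius $r$ around $0$. By a cone we mean a closed convex cone in $\R^n$ with vertex $0$ and nonempty interior.

\begin{defin}[Extensions]
We call $s$ admissible if $s=\infty$ or if $s$ is an integer with $s>n/2+1$. An $H^s$-extension of a spacetime $(M,g)$ is a manifold $\tM$ which contains $M$ as a proper open submanifold, together with a continuous Lorentzian metric $\tg$ of class $H^s_{\mathrm{loc}}$ that restricts to $g$. It is a vacuum extension if $\tg$ satisfies the vacuum equations almost everywhere.
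\end{defin}

The case $s=\infty$ is that of smooth extensions. An admissible $s$ is at least $(n+3)/2$, so $\tg$ is always locally H\"older continuous with exponent $1/2$. Nothing is assumed about the causality or the time-orientability of $\tM$.

\begin{thm}[Boundary charts, {\cite[Section 2, in particular Proposition 2.2]{Sbi18}}]\label{thm: chart}
Let $(\tM,\tg)$ be an extension with continuous metric of a globally hyperbolic spacetime $M$. After possibly reversing the time orientation of $M$, there are a chart $W=(-a,a)\times(-b,b)^n$ of $\tM$, in which $\tg$ is uniformly as close to $\eta$ as we wish, and a Lipschitz function $f:(-b,b)^n\to(-a,a)$ such that:
\begin{itemize}
\item[(i)] $W^-:=\{t<f(x)\}$ is contained in $M$, and $\partial_t$ is future-directed there.
\item[(ii)] $\Hor:=\{t=f(x)\}$ is contained in $\partial M$ and is achronal in $W$.
\end{itemize}
\end{thm}

We always take $\tg$ so close to $\eta$ that $\partial_t$ is timelike, the level sets of $t$ are spacelike and causal vectors have speed less than $2$. Put $W^+:=\{t\geq f(x)\}$. Achronality of $\Hor$ gives
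\begin{equation}\label{eq: future set}
\text{a timelike curve in $W$ which starts in $W^+$ stays in $W^+$,}
\end{equation}
cf.\ \cite[Remark 2.5]{Sbi18}. The set $\Hor$ is disjoint from $M$, but points above $\Hor$ may belong to $M$.

Recall that $\zeta$ is a proximal normal to a closed set $Z\subseteq\R^d$ at $z\in Z$ if there is $\sigma\geq0$ with $\langle\zeta,z'-z\rangle\leq\sigma|z'-z|^2$ for all $z'\in Z$.

\begin{thm}[Weak invariance, {\cite[Section 4.2]{CLSW98}}]\label{thm: invariance}
Let $Z\subseteq\R^d$ be closed. Let $\mathcal F$ be a bounded set-valued map on $\R^d$ with closed graph and nonempty compact convex values in $\R^d$. Suppose that $\min_{v\in\mathcal F(z)}\langle\zeta,v\rangle\leq0$ for all $z\in Z$ and all proximal normals $\zeta$ to $Z$ at $z$. Then every point of $Z$ is the starting point of a Lipschitz curve $c:[0,\infty)\to Z$ with $\dot c\in\mathcal F(c)$ almost everywhere.
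\end{thm}

\begin{defin}[Constraints and wave gauge]\label{def: gauge}
\leavevmode
\begin{itemize}
\item[(i)] We write initial data on $\R^n$ as $u=(\gamma-\delta,k)$, where $\gamma$ is the metric, $\delta$ the Euclidean metric and $k$ the second fundamental form. The constraint map is
\[
\Con(u):=\big(R_\gamma+(\tr_\gamma k)^2-|k|_\gamma^2-2\Lambda,\ \operatorname{div}_\gamma k-d\tr_\gamma k\big).
\]
\item[(ii)] A metric $G$ on a subset of $\R^{n+1}$ is in wave gauge if $\Gamma^\mu(G):=-\Box_Gx^\mu$ vanishes for all $\mu$. The vacuum equations then read
\begin{equation}\label{eq: reduced}
G^{\alpha\beta}\partial_\alpha\partial_\beta G=\mathcal Q(G,\partial G)-\tfrac{4\Lambda}{n-1}G,
\end{equation}
where $\mathcal Q$ is smooth in $G$ and quadratic in $\partial G$.
\end{itemize}
\end{defin}

In wave gauge, the Cauchy data $(G,\partial_tG)|_{t=0}$ are determined by $u$ and by $\nu:=(G_{0\mu}-\eta_{0\mu})|_{t=0}$. Indeed, the definition of $k$ gives $\partial_tG_{ij}$, and the gauge condition then gives $\partial_tG_{0\mu}$. The formulas involve only the values of $\gamma,\nu,k$ and of the first derivatives of $\gamma,\nu$ at the same point. We use the classical existence theorem in the following small data form.

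\begin{thm}[Local Cauchy problem, {\cite{HKM77}, \cite[Chapter VI]{CB09}}]\label{thm: cauchy}
Let $m>n/2+1$ be an integer and put $Y:=H^m(\R^n)\times H^{m-1}(\R^n)$. Let $u\in Y$ and $\nu\in H^m$ be supported in $B_7$, with $\Con(u)=0$ on $B_5$. If $\eps':=|\Lambda|+\|u\|_Y+\|\nu\|_{H^m}$ is small enough, then there is a vacuum metric $G\in C^1\cap H^m$ in wave gauge on
\[
D:=\{0\leq t<2,\ |x|<5-2t\}
\]
with these data. We have $G-\eta=O(\eps')$ in $C^1$, and also in $C^2$ if $m>n/2+2$. For smooth data, $G$ is smooth, depends continuously on $u$ in the $C^\infty$-topology, and depends smoothly on a real parameter whenever $u$ does.\footnote{One solves \eqref{eq: reduced} on $[0,2]\times\R^n$, with $\Lambda$ multiplied by a cutoff which equals $1$ on $B_5$. The gauge condition propagates in $D$ because the lateral boundary of $D$ is spacelike.}
\end{thm}

\begin{rem}[Further standard facts]\label{rem: facts}
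\leavevmode
\begin{itemize}
\item[(i)] Let $G$ be a $C^1$ Lorentzian metric. Let $d\in C^1\cap H^2$ be a vector-valued function with $|G^{\alpha\beta}\partial_\alpha\partial_\beta d|\leq\mathrm{const}\cdot(|d|+|\partial d|)$ almost everywhere. If $d$ and $\partial d$ vanish on a smooth spacelike hypersurface, then $d$ vanishes near it. This is the energy inequality on lens-shaped domains, and it holds on each side separately.
\item[(ii)] If $g$ is smooth and $\Box_gy=0$, then every point of the singular support of $y$ is an interior point of a null geodesic segment contained in the singular support \cite[Theorem 26.1.1]{Hor85}.
\item[(iii)] A maximal globally hyperbolic vacuum development is not a proper open subset of a smooth vacuum spacetime in which its initial hypersurface is still a Cauchy surface \cite{CBG69}.
\end{itemize}
\end{rem}

\section{Horizons and preparations}\label{sec: horizons}
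From now on, $s$ is admissible, $(M,g)$ is a globally hyperbolic vacuum spacetime with an $H^s$-extension $(\tM,\tg)$, and $W$ is a chart as in Theorem \ref{thm: chart}. We set $m:=s$ if $s$ is finite and $m:=n+3$ otherwise.

\begin{lem}[No return from the boundary]\label{lem: no return}
A past-directed causal curve $c:[0,b)\to W^-$ cannot converge to a point of $\Hor$.
\end{lem}
\begin{proof}
Suppose that $c(r)\to q\in\Hor$ as $r\to b$, and let $p\in W^-$ lie vertically below $q$. For $r$ close to $b$, the straight segment from $p$ to $c(r)$ is timelike. By \eqref{eq: future set} it lies in $W^-\subseteq M$. Hence $c(r)$ belongs to the diamond $J^+_M(p)\cap J^-_M(c(0))$. This diamond is a compact subset of $M$, so it is closed in $\tM$. Thus $q\in M$, a contradiction.
\end{proof}

We do not assume that $M$ is maximal, so $\Hor$ need not be a Cauchy horizon. The next notion separates the two possible situations. The idea of touching the boundary of a development with a spacelike hypersurface goes back to \cite{CBG69}.

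\begin{defin}[Initial points]
Let $Z\subseteq W$. A point $z\in Z$ is called an initial point of $Z$ if there is a smooth function $\varphi$ near $z$ such that $\varphi(z)=0$, $\varphi\geq0$ on $Z$ near $z$, and $d\varphi_z$ is positive on all future-directed causal vectors.
\end{defin}

\begin{lem}[Generators]\label{lem: generators}
Let $O\subseteq W$ be open, and let $Z\subseteq O$ be relatively closed and without initial points. Then for every $z\in Z$ there is a Lipschitz curve $c:[0,b]\to\R^{n+1}$ with $c(0)=z$ and $c(b)\in\partial O$, whose restriction to $[0,b)$ is a past-directed causal curve in $Z$.
\end{lem}
\begin{proof}
For $z\in O$ let $\mathcal F(z):=\{v\mid dt(v)=-1,\ \tg_z(v,v)\leq0\}$. For $z\notin O$ let $\mathcal F(z)$ be the closed ball of radius $3$. This map has closed graph and nonempty compact convex values. We check the remaining hypothesis of Theorem \ref{thm: invariance} for the closed set $Z\cup(\R^{n+1}\setminus O)$.

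Outside $O$ it holds because $0\in\mathcal F(z)$. If it failed for a proximal normal $\zeta$ at $z\in Z$, then $\zeta$ would be positive on all past-directed causal vectors. The function $\varphi(z')=-\langle\zeta,z'-z\rangle+\sigma|z'-z|^2$ would then make $z$ an initial point.

So the theorem provides a curve which remains in $Z$ as long as it is in $O$. During this time $t$ decreases at unit rate, so the curve reaches $\partial O$ at some first parameter $b$.
\end{proof}

For smooth metrics, horizons are known to be semi-convex or semi-concave, depending on the time direction \cite{CDGH01}. We need only a weak consequence of this, but we need it for H\"older continuous metrics.

\begin{prop}[Cone condition]\label{prop: cone}
Suppose that $W^+$ has no initial point. Let $\inf f<t_0<\sup f$, and put $\Omega_0:=\{f>t_0\}$ and $F_0:=\{f\leq t_0\}$. Then there are a point $x_0\in\partial\Omega_0$, a ball $B\subseteq(-b,b)^n$ around $x_0$ and a cone $C$ such that $((F_0\cap B)+C)\cap B\subseteq F_0$.
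\end{prop}
\begin{proof}
Boundaries are taken in the cube $(-b,b)^n$. As the cube is connected, $\partial\Omega_0$ is nonempty.

We first show that each $x\in\partial\Omega_0$ is the vertex of a truncated cone contained in $F_0$. By an affine change of coordinates which respects the time orientation, we arrange that $(t_0,x)$ is the origin, that our slice is $\{t=0\}$ and that $\tg(0)=\eta$. By H\"older continuity there is $\kappa>0$ such that, for small $r$, the following holds on $\{|t|\leq r,\ |x|\leq3r\}$: causal vectors have speed at most $1+\kappa\sqrt r$, and vectors of speed at most $1-\kappa\sqrt r$ are timelike.

Lemma \ref{lem: generators} gives a past-directed causal curve $r\mapsto(-r,c(r))$ in $W^+$ with $c(0)=0$. Applying \eqref{eq: future set} to straight segments which start on this curve, we find that
\begin{equation}\label{eq: balls}
F_0\text{ contains the closed ball with centre $c(r)$ and radius $r(1-\kappa\sqrt r)$.}
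\end{equation}
The origin is not an interior point of $F_0$. Hence $e(r):=c(r)/r$ satisfies $|e(r)|\geq1-\kappa\sqrt r$. On the other hand, $e(r)$ is the midpoint of $e(r/2)$ and $\frac2r(c(r)-c(r/2))$, and both of these vectors have length at most $1+\kappa\sqrt r$. The parallelogram law yields
\[
|e(r)-e(r/2)|^2\leq(1+\kappa\sqrt r)^2-(1-\kappa\sqrt r)^2=4\kappa\sqrt r.
\]
So $e(2^{-j})$ converges to a unit vector $e$. By \eqref{eq: balls}, for large $j$ the set $F_0$ contains the closed ball with centre $2^{-j}e$ and radius $\frac34 2^{-j}$. This ball contains all points $\rho e'$ with $2^{-j-1}\leq\rho\leq2^{-j}$ and $|e'-e|\leq\frac14$. Taking the union over $j$, we obtain the desired truncated cone. \\

We return to the original coordinates. Consider the countably many pairs $(C,l)$, where $C$ is a cone generated by finitely many rational vectors and $l>0$ is rational. The sets
\[
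\{x\in\partial\Omega_0\mid (x+(C\cap B_l))\cap\Omega_0=\emptyset\}
\]
are closed in $\partial\Omega_0$, and by the first step they cover it. Since $\partial\Omega_0$ is locally compact, Baire's theorem shows that one of them contains $\partial\Omega_0\cap B$ for some ball $B$ centred on $\partial\Omega_0$. We take the diameter of $B$ smaller than $l$.

Suppose that $x\in F_0\cap B$ and $x'\in\Omega_0\cap B$ satisfy $x'-x\in C$. The segment between them contains a point $x''\in\partial\Omega_0\cap B$, and $x'\in x''+(C\cap B_l)$. This contradicts the choice of $B$.
\end{proof}

We now magnify a small neighbourhood of a boundary point. The cone is unaffected by this, while the metric becomes almost flat. Put
\[
Q:=(-2,2)\times B_8,\qquad K_0:=\{0\leq t<1,\ |x|<3-2t\},\qquad K:=K_0\cap\{t>0\}.
\]

\begin{defin}[$\eps$-charts]\label{def: eps chart}
An $\eps$-chart with cone $C$ consists of new affine coordinates on $W$, in which $W\supseteq Q$ and $\partial_t$ is future-directed on $Q$, and of a constant rescaling of $\tg$ (and accordingly of $g$ and $\Lambda$), such that:
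\begin{itemize}
\item[(i)] $|\Lambda|+\|\tg-\eta\|_{H^m(Q)}+\|(\tg-\eta)|_{t=0}\|_{H^m(B_8)}+\|\partial_t\tg|_{t=0}\|_{H^{m-1}(B_8)}\leq\eps$.
\item[(ii)] The sets $\Omega:=\{x\in B_8\mid(0,x)\in W^-\}$ and $F:=B_8\setminus\Omega$ satisfy $(F+C)\cap B_8\subseteq F$.
\item[(iii)] $\Hor\cap K\neq\emptyset$.
\end{itemize}
\end{defin}

\begin{prop}[Existence of $\eps$-charts]\label{prop: eps chart}
There is a cone $C$ such that $\eps$-charts with cone $C$ exist for all $\eps>0$. If $W^+$ has an initial point, they can be chosen with $F=\emptyset$.
\end{prop}
\begin{proof}
Let $v\in H^j_{\mathrm{loc}}$ be defined near $0\in\R^d$, with an integer $j>d/2$. Then $v(r\,\cdot)\to v(0)$ in $H^j$ of every ball as $r\to0$. Indeed, the convergence is uniform, the derivatives of order $j$ are $O(r^{j-d/2})$ in $L^2$, and the remaining ones are handled by interpolation. Dilating the coordinates and multiplying the metric by $r^{-2}$ replaces the components of $\tg$ by $\tg(r\,\cdot)$, those of $\partial_t\tg$ by $r(\partial_t\tg)(r\,\cdot)$, and $\Lambda$ by $r^2\Lambda$. \\

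Suppose that $W^+$ has an initial point $z$, with function $\varphi$. Then $z\in\Hor$. Choose affine coordinates centred at $z$ such that $\tg(0)=\eta$ and $d\varphi_0$ is a positive multiple of $dt$. After dilating with small $r$, the norm of $\tg-\eta$ in $H^m((-3,3)\times B_8)$ is as small as we like. Also, $\varphi<0$ on $(-3,-\frac14]\times B_8$, so this set lies in $W^-$. By Fubini's theorem there is $t_1\in(-\frac12,-\frac14)$ at which the two slice norms in (i) are bounded by a fixed multiple of the spacetime norm. We translate this slice to $t=0$. Then $F=\emptyset$, any cone will do, and $z=(|t_1|,0)\in K$. \\

Suppose now that $W^+$ has no initial point. Then $f$ is not constant. By Fubini's theorem there is $t_0\in(\inf f,\sup f)$ such that the traces of $\tg$ and $\partial_t\tg$ on $\{t=t_0\}$ lie in $H^m_{\mathrm{loc}}$ and $H^{m-1}_{\mathrm{loc}}$, respectively. Take $x_0$ from Proposition \ref{prop: cone}. Choose affine coordinates centred at $(t_0,x_0)$ in which the slice is $\{t=0\}$ and $\tg(0)=\eta$, and let $C$ be the cone of that proposition in the new coordinates.

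Now dilate with small $r$. Property (i) follows from the first paragraph with $(j,d)=(m,n+1)$, $(m,n)$ and $(m-1,n)$. Property (ii) holds as soon as $B_8\subseteq B$. For (iii), pick $x\in\Omega$ with $|x|<\frac1{10}$. The origin lies in $W^+$, so $(\frac12,x)\in W^+$ by \eqref{eq: future set}. Hence the vertical segment from $(0,x)$ to $(\frac12,x)$ meets $\Hor$ in a point of $K$.
\end{proof}

For the rest of the paper we work in an $\eps$-chart with cone $C$. The constants in $\lesssim$ and $O(\eps)$ depend only on $n$, $m$ and $C$, and $\eps$ is small in terms of these. In particular, causal vectors over $Q$ have speed less than $2$. The seam along which we will glue, without and with its base, is
\[
A:=K\cap W^-,\qquad A_0:=K_0\cap W^-.
\]

\begin{lem}[Propagation in the seam]\label{lem: propagation}
Let $Z\subseteq A_0$ be relatively closed, disjoint from $\{t=0\}$ and without initial points. Then $Z=\emptyset$.
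\end{lem}
\begin{proof}
Otherwise, Lemma \ref{lem: generators} with $O=A$ gives a past-directed causal curve in $Z$ which converges to a point $p\in\partial A$. Its speed is less than $2$, so $p\in K_0$. By Lemma \ref{lem: no return} we have $p\notin\Hor$, hence $p\in A_0$. As $Z$ is closed in $A_0$, we get $p\in Z\subseteq A$. But $A$ is open, a contradiction.
\end{proof}

\section{Gluing vacuum spacetimes}\label{sec: gluing}
The data induced by $\tg$ on $\{t=0\}$ satisfy the constraints on $\Omega$, but possibly not on $F$. We correct them inside $F$, evolve them, identify the result with $g$ along $A$, and glue. Fix cutoffs $\theta\in C_c^\infty(B_6)$ and $\vartheta\in C_c^\infty(B_7)$ with $\theta=1$ on $B_5$ and $\vartheta=1$ on $B_6$.

For a symmetric tensor $h$ put $\bar h:=h-(\tr_\delta h)\delta$. This operation is invertible. We have
\[
\Con(u)=Lu+N(u)-(2\Lambda,0),\qquad L(h,k)=(\partial_i\partial_j\bar h^{ij},\ \partial_i\bar k^{ij}).
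\]
Since $m-1>n/2$, the space $H^{m-1}$ is an algebra and acts on $H^{m-2}$ by multiplication. So $N$ is a smooth map from a neighbourhood of $0\in Y$ to $H^{m-2}$, with $N(0)=0$ and $DN(0)=0$. The following operator, and its use in a fixed point argument, are due to Mao and Tao \cite{MT22}. We include the short verification.

\begin{lem}[Conic solution operator]\label{lem: conic}
There is a linear operator $S$ on compactly supported distributions which commutes with translations, satisfies $LS=\mathrm{id}$, and enlarges supports at most by adding $C$. The operator $T:=\vartheta S\vartheta$ is bounded from $H^j$ to $H^{j+2}\times H^{j+1}$ for every integer $j\geq0$.
\end{lem}
\begin{proof}
Choose $\chi\in C^\infty(\Sph^{n-1})$ with support in $C$ and integral $1$. Put $E^{ij}(x):=\chi(x/|x|)\,x^ix^j|x|^{-n}$. For a test function $v$, polar coordinates give
\[
\int E^{ij}\partial_i\partial_jv\,dx=\int_{\Sph^{n-1}}\chi(e)\int_0^\infty r\,\frac{d^2}{dr^2}v(re)\,dr\,de=v(0).
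\]
So $\partial_i\partial_jE^{ij}$ is the Dirac measure. For $\omega=(\omega^0,\omega^1,\dots,\omega^n)$ we define $S\omega=(h,k)$ by
\[
\bar h^{ij}=E^{ij}*\omega^0,\qquad\bar k^{ij}=\partial_l\big(E^{il}*\omega^j+E^{jl}*\omega^i-E^{ij}*\omega^l\big).
\]
In $\partial_i\bar k^{ij}$ the last two terms cancel, hence $LS=\mathrm{id}$. The kernel $E$ is supported in $C$, which gives the claim on supports. Both $E$ and $\partial E$ are locally integrable. The distribution $\partial^2E$ is homogeneous of degree $-n$ and smooth away from $0$. Its Fourier transform is therefore homogeneous of degree $0$ and smooth away from $0$, hence bounded. This gives the bounds for $T$.
\end{proof}

\begin{prop}[Correcting the constraints]\label{prop: constraints}
There is $\rho>0$, depending only on $n$, $m$ and $C$, such that for $|\Lambda|<\rho$ there is a smooth map $U$ from $\{\|u\|_Y<\rho\}$ to $Y$ with the following properties.
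\begin{itemize}
\item[(i)] $\Con(U(u))=0$ on $B_5$, the difference $U(u)-u$ is supported in $B_7$, and $\|U(u)\|_Y\lesssim\|u\|_Y+|\Lambda|$.
\item[(ii)] If $\Con(u)=0$ on $\Omega\cap B_6$, then $U(u)=u$ on $\Omega$.
\item[(iii)] For every $j\geq0$, the map $U$ restricts to a smooth map between the corresponding subsets of $H^{m+j}\times H^{m-1+j}$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Consider the fixed point problem
\begin{equation}\label{eq: fixed point}
\omega=-\theta\big(Lu+N(u+T\omega)-(2\Lambda,0)\big),\qquad\omega\in H^{m-2}.
\end{equation}
As $DN(0)=0$, the right hand side is $\frac12$-Lipschitz in $\omega$ when $u$ and $\omega$ lie in small balls. Its value at $\omega=0$ is $\lesssim\|u\|_Y+|\Lambda|$. For small $\rho$ there is thus a unique small solution $\omega(u)$. It obeys the same bound, and it is smooth in $u$ by the implicit function theorem. Put $U(u):=u+T\omega(u)$. Since $\omega$ is supported in $B_6$, we have $LT\omega=\omega$ on $B_6$. So on $B_5$, equation \eqref{eq: fixed point} says that $\Con(U(u))=0$. \\

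(ii) Suppose that $\omega$ vanishes on $\Omega$. Then $\vartheta\omega$ is supported in $F$, so $T\omega$ is supported in $(F+C)\cap B_7\subseteq F$. On $\Omega$, the right hand side of \eqref{eq: fixed point} is therefore $-\theta\Con(u)=0$. Hence all iterates starting from $\omega=0$ vanish on $\Omega$, and so do $\omega(u)$ and $T\omega(u)$. \\

(iii) We use the parameter trick, cf.\ \cite{Ang90}. Let $\tau_a$ denote translation by $a\in\R^n$, and replace $\theta,\vartheta$ in \eqref{eq: fixed point} and in $T$ by $\tau_a\theta,\tau_a\vartheta$. The new equation depends smoothly on $a$, so its small solution $\omega(a,u)\in H^{m-2}$ is smooth in $(a,u)\in\R^n\times Y$. Uniqueness gives $\tau_a\omega(u)=\omega(a,\tau_au)$. If $u\in H^{m+j}\times H^{m-1+j}$, then $a\mapsto\tau_au$ is a $C^j$-map into $Y$, and we can differentiate this identity $j$ times at $a=0$. This expresses each $\partial^\alpha\omega(u)\in H^{m-2}$ with $|\alpha|\leq j$ as a smooth function of the derivatives $\partial^\beta u\in Y$ with $|\beta|\leq j$.
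\end{proof}

Put $\hat g:=\eta+\vartheta(\tg-\eta)$ on $(-2,2)\times\R^n$. From now on, $u$ and $\nu$ denote the data which $\hat g$ induces on $\{t=0\}$. They are supported in $B_7$ and have size $O(\eps)$ in $Y$ and $H^m$, respectively. Moreover, $\Con(u)=0$ on $\Omega\cap B_6$, because $\hat g=g$ near these points.

For later use we allow an additional perturbation. Let $\mathcal W$ be the Fr\'echet space of pairs of smooth symmetric tensors supported in the compact set $F\cap\overline{B_4}$, and let
\[
\mathcal B:=\{w\in\mathcal W\mid\|w\|_Y<\eps\}.
\]

\begin{defin}[The patch]
For $w\in\mathcal B$, let $G_w$ be the vacuum metric on $D$ which Theorem \ref{thm: cauchy} assigns to the data $U(u+w)$ and $\nu$.
\end{defin}

By Proposition \ref{prop: constraints}, we have $U(u+w)=u$ on $\Omega$ and $G_w=\eta+O(\eps)$ in $C^1$. The metric $G_w$ is of class $H^s_{\mathrm{loc}}$, also when $s=\infty$. Next we construct the identifying map. It is important that it is defined on both sides of $\Hor$, as this will make the glued space Hausdorff.

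\begin{lem}[The identifying map]\label{lem: y}
There is a $C^1$-diffeomorphism $y$ from $K_0$ onto a subset of $D$ with the following properties.
\begin{itemize}
\item[(i)] $y=\mathrm{id}+O(\eps)$ in $C^1$, and on $\{t=0\}$ we have $y=\mathrm{id}$ and $dy=\mathrm{id}$.
\item[(ii)] On $A_0$, the map $y$ is smooth and $\Box_gy^\mu=0$. If $s=\infty$, then $y$ is smooth on $K_0$.
\end{itemize}
\end{lem}
\begin{proof}
We solve $\Box_{\hat g}y^\mu=0$ on $[0,1]\times\R^n$ with the Cauchy data of $x^\mu$. For $v^\mu:=y^\mu-x^\mu$ and $\Gamma:=\Gamma(\hat g)$, this is the linear problem
\begin{equation}\label{eq: wave coordinates}
\hat g^{\alpha\beta}\partial_\alpha\partial_\beta v^\mu-\Gamma^\alpha\partial_\alpha v^\mu=\Gamma^\mu,\qquad(v,\partial_tv)|_{t=0}=0.
\end{equation}
By Definition \ref{def: eps chart}(i), $\hat g-\eta$ is $O(\eps)$ in $L^\infty_tH^{m-1}_x$, and $\partial\hat g$ is $O(\eps)$ in $L^2_tH^{m-1}_x$. Since $H^{m-1}$ is an algebra, $\Gamma$ is $O(\eps)$ in $L^2_tH^{m-1}_x$ as well.

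Divide \eqref{eq: wave coordinates} by $\hat g^{00}$ and apply up to $m-1$ spatial derivatives. At each time, the commutator terms are bounded in $L^2$ by a multiple of $\|\partial\hat g\|_{H^{m-1}}\|\partial v\|_{H^{m-1}}$, because $H^i\cdot H^j\subseteq L^2$ for $i,j\geq0$ with $i+j=m-1>n/2$. The energy inequality and Gronwall's lemma give
\[
\sup_{0\leq t\leq1}\|\partial v\|_{H^{m-1}}\lesssim\|\Gamma\|_{L^1_tH^{m-1}_x}\exp\big(\mathrm{const}\cdot\|\partial\hat g\|_{L^1_tH^{m-1}_x}\big)\lesssim\eps.
\]
A solution with this bound is obtained by mollifying $\hat g$ and taking a weak limit. If $s=\infty$, we simply take the smooth solution. The equation gives $\partial_t^2v\in L^2_tH^{m-2}_x$. By interpolation, $\partial v$ is continuous in $t$ with values in $H^\sigma$ for $n/2<\sigma<m-1$. Hence $v\in C^1\cap H^2$ and $\|v\|_{C^1}\lesssim\eps$. As $K_0$ is convex, $y$ is a diffeomorphism onto its image. This image lies in $D$, since $|v|\lesssim\eps t$.

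It remains to prove smoothness on $A_0$, where $\hat g=g$ is smooth. Near a point of $A_0\cap\{t=0\}$ the problem has a smooth solution, which equals $y$ by Remark \ref{rem: facts}(i). So the singular support of $y|_{A_0}$ does not meet $\{t=0\}$. By Remark \ref{rem: facts}(ii) it has no initial point. Hence it is empty by Lemma \ref{lem: propagation}.
\end{proof}

\begin{prop}[The identification preserves the metric]\label{prop: isometry}
For every $w\in\mathcal B$ we have $y^*G_w=g$ on $A_0$.
\end{prop}
\begin{proof}
Write $G:=G_w$ and $G':=y_*g$. By Lemma \ref{lem: y}(ii), $G'$ is a smooth vacuum metric in wave gauge on $y(A_0)$. By Lemma \ref{lem: y}(i), it induces the data $u$ and $\nu$ on $\Omega\cap B_3$, and so does $G$. As explained after Definition \ref{def: gauge}, the Cauchy data of $d:=G-G'$ therefore vanish on $\Omega\cap B_3$. Both metrics solve \eqref{eq: reduced}, so
\[
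G^{\alpha\beta}\partial_\alpha\partial_\beta d=\mathcal Q(G,\partial G)-\mathcal Q(G',\partial G')-\tfrac{4\Lambda}{n-1}d+(G'^{\alpha\beta}-G^{\alpha\beta})\partial_\alpha\partial_\beta G'.
\]
Since $G\in C^1$ and $G'$ is smooth, the right hand side is bounded by a multiple of $|d|+|\partial d|$ on each compact subset of $y(A_0)$.

Let $Z$ be the support of $d\circ y$ in $A_0$. By Remark \ref{rem: facts}(i), it does not meet $\{t=0\}$. Suppose that $z$ is an initial point of $Z$, with function $\varphi$. Near $y(z)$, the difference $d$ vanishes on $y(\{\varphi<0\})$. So it vanishes to first order on the hypersurface $y(\{\varphi=0\})$, which is spacelike for $G'$ and hence for $G$. By Remark \ref{rem: facts}(i), $d=0$ near $y(z)$, contradicting $z\in Z$. Now Lemma \ref{lem: propagation} gives $Z=\emptyset$.
\end{proof}

\begin{defin}[The amalgamation]
Let $V:=y(K)$, an open subset of $\R^{n+1}$. The amalgamation $X:=M\sqcup_AV$ is the quotient of $M\sqcup V$ by the relation $p\sim y(p)$ for $p\in A$. We regard $M$ and $V$ as subsets of $X$, and put $V^+:=X\setminus M=y(K\cap W^+)$. For $w\in\mathcal B$, we let $g_w$ be the metric which equals $g$ on $M$ and $G_w$ on $V$.
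\end{defin}

Points of $M$ which happen to lie above $\Hor$ in the chart $W$ are not identified with anything. Note also that $X$ does not depend on $w$.

\begin{prop}[The amalgamation is an extension]\label{prop: extension}
For every $w\in\mathcal B$, the pair $(X,g_w)$ is a time-oriented vacuum $H^s$-extension of $(M,g)$.
\end{prop}
\begin{proof}
The map $y|_A$ is a smooth diffeomorphism between open subsets of $M$ and $V$. So $X$ has a smooth atlas in which $M$ and $V$ are open submanifolds, and it is second countable. By Definition \ref{def: eps chart}(iii), both $A$ and $V^+$ are nonempty. Thus $X$ is connected and $X\neq M$.

To show that $X$ is Hausdorff, we check that the graph of $y|_A$ is closed in $M\times V$. Let $p_j\in A$ with $p_j\to p$ in $M$ and $y(p_j)\to y(z)$, where $z\in K$. Then $p_j\to z$ in $K$, and since $\tM$ is Hausdorff, $z=p$. This point lies in $W^-\cup\Hor$ and in $M$, hence in $W^-$. So $p=z\in A$, as required.

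The metric $g_w$ is well defined by Proposition \ref{prop: isometry}. It is vacuum and of class $H^s_{\mathrm{loc}}$ on both $M$ and $V$. We orient $V$ by $\partial_t$. Since $dy=\mathrm{id}+O(\eps)$, this agrees with the time orientation of $M$ on the seam.
\end{proof}

The next two statements are the counterparts of \cite[Lemma 3.3]{Rot23} and \cite[Propositions 5.1 \& 5.4]{Rot23}.

\begin{lem}[Single crossing]\label{lem: crossing}
No causal curve in $(X,g_w)$ runs from $V^+$ to $M$. Thus $J^-_X(M)=M$, and every causal curve passes between $M$ and $V^+$ at most once.
\end{lem}
\begin{proof}
Suppose that there is such a curve. Reverse it, and stop at its first point in the closed set $V^+$. This gives a past-directed causal curve $c:[0,b]\to X$ with $c([0,b))\subseteq M$ and $c(b)\in V^+$. For $r<b$ close to $b$, we have $c(r)\in V\cap M=y(A)$. There, $y^{-1}\circ c$ is a past-directed $g$-causal curve in $W^-$. It converges to a point of $W^+$, which must lie on $\Hor$. This contradicts Lemma \ref{lem: no return}.
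\end{proof}

\begin{prop}[Inherited causality conditions]\label{prop: inheritance}
Let $w\in\mathcal B$.
\begin{itemize}
\item[(i)] $(X,g_w)$ is causal.
\item[(ii)] If $s=\infty$ and $F=\emptyset$, then every Cauchy surface of $M$ is a Cauchy surface of $X$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By Lemma \ref{lem: crossing}, a closed causal curve lies entirely in $M$ or entirely in $V^+$. The first is excluded by global hyperbolicity. The second is excluded because $t$ increases strictly along causal curves in $V$. \\

(ii) Let $c$ be an inextendible timelike curve in $X$, and suppose that it stays in $V^+$. Since $y^*G_w=\eta+O(\eps)$, the curve $y^{-1}\circ c$ has increasing $t$ and speed less than $2$. So it has a past limit point in $K_0\cap W^+$. As $F=\emptyset$, this point lies in $K$, and $c$ has a past endpoint in $X$, a contradiction.

Hence $c$ meets $M$. By Lemma \ref{lem: crossing}, it does so in an initial interval. This part of $c$ is inextendible in $M$, so it meets every Cauchy surface of $M$ exactly once.
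\end{proof}

\begin{ex}[Strong causality is not inherited]
Consider the flat metric $-2\,dt\,d\phi-t\,d\phi^2+|dx'|^2$ on $\R\times\Sph^1\times\R^{n-1}$. This is Misner space times a Euclidean factor, and it extends the globally hyperbolic region $M=\{t<0\}$. The curves $t=-\lambda e^{-\phi/2}$, $x'=\mathrm{const}$, with $\lambda>0$, are null and lie in $M$. For small $\lambda$, such a curve starts arbitrarily close to a given point of $\{t=0\}$ and comes back arbitrarily close to it after one revolution. These curves are still present in $X$, so $X$ is not strongly causal.
\end{ex}

We can now assemble the first main result.

\begin{thm}[Vacuum extension]\label{thm: main}
Let $s=\infty$, or let $s>n/2+1$ be an integer. If a globally hyperbolic vacuum spacetime $M$ has an $H^s$-extension, then it has a vacuum $H^s$-extension $X$. Moreover, $X$ can be chosen time-oriented and causal, with $J^-_X(M)=M$ or $J^+_X(M)=M$.
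\end{thm}
\begin{proof}
Take the cone $C$ of Proposition \ref{prop: eps chart}, and then an $\eps$-chart with $\eps$ small in terms of $n$, $m$ and $C$. Apply Propositions \ref{prop: extension} and \ref{prop: inheritance}(i) and Lemma \ref{lem: crossing} with $w=0$. Finally, undo the constant rescaling of the metric and, if it was made, the reversal of the time orientation.
\end{proof}

\begin{cor}[Geroch's question and cosmic censorship]
\leavevmode
\begin{itemize}
\item[(i)] A globally hyperbolic spacetime which is maximal among smooth vacuum spacetimes, or only among the causal ones, has no smooth extension at all.
\item[(ii)] Let $s$ be admissible. The smooth vacuum data whose maximal development has no $H^s$-extension are exactly those whose maximal development has no vacuum $H^s$-extension. Hence the two corresponding formulations of strong cosmic censorship are equivalent, for every class of smooth vacuum data and every notion of genericity.
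\end{itemize}
\end{cor}

\section{The loss of determinism}\label{sec: nonunique}
In this section $s=\infty$, and $M$ is a maximal globally hyperbolic development. We show that varying $w$ changes the geometry arbitrarily close to the horizon. This is not automatic. The support of $w$ lies on $\{t=0\}$, outside $V$, and its effect near a given point might vanish or be a change of coordinates.

Fix $q\in y(\Hor\cap K)$, which is a point of $\partial M\subseteq X$. Since $m=n+3$, the corrected data are $O(\eps)$ in $C^2\times C^1$, and $G_w=\eta+O(\eps)$ in $C^2$, uniformly in $w\in\mathcal B$.

\begin{lem}[Light rays from the free region]\label{lem: rays}
Let $w\in\mathcal B$, and let $O\subseteq V$ be a neighbourhood of $q$. Then some future-directed null geodesic of $G_w$ starts at a point $(0,x_*)$ with $x_*\in B_3\cap\operatorname{int}F$ and meets $O$.
\end{lem}
\begin{proof}
The set $W^+$ has no initial point. Otherwise, Proposition \ref{prop: eps chart} would provide charts with $F=\emptyset$ and arbitrarily small $\eps$. Propositions \ref{prop: extension} and \ref{prop: inheritance}(ii), applied in such a chart, would contradict Remark \ref{rem: facts}(iii).

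We can therefore apply Lemma \ref{lem: generators} to the subset $K\cap W^+$ of $K$. It gives a past-directed $\tg$-causal curve $c$ in $W^+$ from $y^{-1}(q)$ to $\partial K$. Its speed is less than $2$, so it ends at a point $(0,x_1)$ with $x_1\in F\cap B_3$. If a point of $c$ were strictly above $\Hor$, then $y^{-1}(q)$ would lie in the chronological future of the point of $\Hor$ below it. This contradicts achronality. So $c$ lies in $\Hor$, and being achronal, it is a null geodesic of $\tg$ up to parametrization.

The smooth metrics $y^*G_w$ and $\tg$ agree on $A$, hence they agree to all orders on $\Hor\cap K$. Thus $y\circ c$ is a null geodesic of $G_w$ joining $q$ and $(0,x_1)$. By Definition \ref{def: eps chart}(ii), $x_1$ is a limit of interior points of $F$. The claim follows from the continuous dependence of null geodesics on their initial conditions.
\end{proof}

The next proof uses the geometric optics construction of Lax \cite{Lax57}, to leading order only.

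\begin{prop}[Radiation reaches the horizon]\label{prop: radiation}
Let $w_0\in\mathcal B$ and $G:=G_{w_0}$. Let $O$ be a coordinate ball around $q$ with $\overline O\subseteq V$. Then there is $w\in\mathcal W$ such that
\[
h:=\frac{d}{d\sigma}\Big|_{\sigma=0}G_{w_0+\sigma w}
\]
is not of the form $\mathcal L_\Xi G$ on $O$ for any vector field $\Xi$ that is smooth on $\overline O$.
\end{prop}
\begin{proof}
Suppose that $h=\mathcal L_\Xi G$ on $O$ for every $w$, with $\Xi$ depending on $w$. Let $\dot R$ be the variation of the curvature tensor in the direction $h$. Commuting covariant derivatives gives the usual identity
\[
\nabla_\alpha\nabla_\beta\Xi_\mu=\tfrac12(\nabla_\alpha h_{\beta\mu}+\nabla_\beta h_{\alpha\mu}-\nabla_\mu h_{\alpha\beta})+(\Riem*\,\Xi)_{\alpha\beta\mu},
\]
where the last term is a contraction. So $\|\Xi\|_{H^2(O)}$ is bounded by a multiple of $\|h\|_{H^1(O)}+\|\Xi\|_{H^1(O)}$. By Rellich's theorem, the operator $\Xi\mapsto\mathcal L_\Xi G$ from $H^2(O)$ to $H^1(O)$ has closed range. After subtracting a Killing field, we may thus assume that $\|\Xi\|_{H^2(O)}$ is bounded by a multiple of $\|h\|_{H^1(O)}$. Since $\dot R=\mathcal L_\Xi\Riem$ contains only first derivatives of $\Xi$, we obtain
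\begin{equation}\label{eq: gauge bound}
\|\dot R\|_{L^2(O)}\leq c_O\|h\|_{H^1(O)},
\end{equation}
with $c_O$ independent of $w$. The map $w\mapsto h$ is linear, so \eqref{eq: gauge bound} extends to complex-valued $w$. We violate it with data of large frequency $\lambda$. Below, the constants in $O(\lambda^{-1})$ may depend on everything except $\lambda$, while those in $O(\eps)$ still depend only on $n$ and $C$. \\

\emph{The phases.} Let $\ell$ be the geodesic of Lemma \ref{lem: rays}, starting at $(0,x_*)$. Let $\xi\in\R^n$ be the spatial part of the covector $G(\dot\ell,\cdot)$ at this point, normalized to $|\xi|=1$. We work on $D':=\{0\leq t\leq\frac32,\ |x|\leq4-2t\}$, which contains $V$ and the part of $\ell$ before it reaches $O$. As $G=\eta+O(\eps)$ in $C^2$, the method of characteristics gives smooth solutions $\psi_\pm$ of the eikonal equation of $G$ on $D'$ with
\[
\psi_\pm|_{t=0}=\xi\cdot x,\qquad\psi_\pm=\xi\cdot x\mp t+O(\eps)\ \text{ in }C^2.
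\]
The curve $\ell$ is an integral curve of the gradient of $\psi_+$. \\

\emph{The data.} Write $U_0:=U(u+w_0)=(\gamma-\delta,k)$. Since $n\geq3$, there is a smooth symmetric tensor $a$, compactly supported in $B_3\cap\operatorname{int}F$, with
\[
a(x_*)\neq0,\qquad\gamma^{ij}a_{ij}=0,\qquad\gamma^{ij}\xi_ia_{jl}=0.
\]
Take $w:=(\lambda^{-2}ae^{i\lambda\xi\cdot x},0)$. For a variation $(\dot\gamma,0)$, the only second order terms in $D\Con(U_0)$ are $\operatorname{div}_\gamma\operatorname{div}_\gamma\dot\gamma-\Delta_\gamma\tr_\gamma\dot\gamma$. Their leading parts vanish by the choice of $a$, so $D\Con(U_0)w=O(\lambda^{-1})$ in $L^2$. Differentiating \eqref{eq: fixed point} in the direction $w$ gives
\[
\dot\omega=-\theta\,D\Con(U_0)w-\theta\,DN(U_0)T\dot\omega.
\]
The differential operator $DN(U_0)$ has coefficients of size $O(\eps)$. By Lemma \ref{lem: conic}, $\theta\,DN(U_0)T$ therefore has norm $O(\eps)$ on $L^2$. Hence $\dot\omega=O(\lambda^{-1})$ in $L^2$, and the variation of the corrected data is
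\[
(\dot\gamma,\dot k)=w+T\dot\omega=w+O(\lambda^{-1})\ \text{ in }H^2\times H^1.
\]
Extend $a$ to a spacetime tensor by $a_{0\mu}:=0$. Since $\nu$ is kept fixed, the Cauchy data of $h$ are
\[
(h,\partial_th)|_{t=0}=(\lambda^{-2}a,\ \lambda^{-1}b)\,e^{i\lambda\xi\cdot x}+O(\lambda^{-1})\ \text{ in }H^2\times H^1.
\]
Here $b$ is smooth, independent of $\lambda$ and pointwise linear in $a$. It comes from the terms of $\partial_th$ which contain $\partial\dot\gamma$. On the flat background, the only such terms occur in $\partial_th_{0j}=\partial_i\dot\gamma_{ij}-\frac12\partial_j\dot\gamma_{ii}$, and their leading part vanishes for an amplitude which is transverse and trace-free with respect to $\delta$. Our background is $O(\eps)$-close to the flat one, so $|b|=O(\eps)|a|$ pointwise. \\

\emph{The evolution.} Linearizing \eqref{eq: reduced} gives $G^{\alpha\beta}\partial_\alpha\partial_\beta h=\mathsf A^\alpha\partial_\alpha h+\mathsf Bh$, with smooth matrices $\mathsf A^\alpha=O(\eps)$ and $\mathsf B$. Define amplitudes $a_\pm$ on $\{t=0\}$ by
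\[
a_++a_-=a,\qquad i(\partial_t\psi_+\,a_++\partial_t\psi_-\,a_-)=b,
\]
and extend them to $D'$ by the transport equations
\[
2G^{\alpha\beta}\partial_\alpha\psi_\pm\,\partial_\beta a_\pm+\big(G^{\alpha\beta}\partial_\alpha\partial_\beta\psi_\pm-\mathsf A^\alpha\partial_\alpha\psi_\pm\big)a_\pm=0.
\]
Initially $a_\pm=\frac12a+O(\eps)|a|$, and the coefficient in brackets is $O(\eps)$. Hence
\begin{equation}\label{eq: amplitude}
a_+=\tfrac12a(x_*)+O(\eps)|a(x_*)|\quad\text{along }\ell.
\end{equation}
The sum $\lambda^{-2}\sum_\pm a_\pm e^{i\lambda\psi_\pm}$ solves the equation for $h$ up to an error which is $O(\lambda^{-1})$ in $C^1$. Its Cauchy data differ from those of $h$ by $O(\lambda^{-1})$ in $H^2\times H^1$. The energy inequality on $D'$ gives
\[
h=\lambda^{-2}\big(a_+e^{i\lambda\psi_+}+a_-e^{i\lambda\psi_-}\big)+O(\lambda^{-1})\ \text{ in }H^2(D').
\]
In particular, $\|h\|_{H^1(O)}\to0$ as $\lambda\to\infty$. \\

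\emph{The curvature.} Up to an overall sign convention, and up to terms with at most one derivative of $h$, the component $\dot R_{0i0j}$ equals
\[
-\tfrac12\big(\partial_t^2h_{ij}+\partial_i\partial_jh_{00}-\partial_t\partial_ih_{0j}-\partial_t\partial_jh_{0i}\big).
\]
So $\dot R_{0i0j}=R^+_{ij}e^{i\lambda\psi_+}+R^-_{ij}e^{i\lambda\psi_-}+O(\lambda^{-1})$ in $L^2(O)$, where $R^\pm$ are smooth and independent of $\lambda$. By \eqref{eq: amplitude}, we have $R^+=\frac14a(x_*)+O(\eps)|a(x_*)|\neq0$ along $\ell$, which meets $O$. Since $\partial_t(\psi_+-\psi_-)$ has no zeros, the mixed term in the squared $L^2$-norm tends to zero by the Riemann--Lebesgue lemma. Therefore
\[
\liminf_{\lambda\to\infty}\|\dot R\|^2_{L^2(O)}\geq\int_O|R^+|^2+|R^-|^2>0.
\]
This contradicts \eqref{eq: gauge bound}.
\end{proof}

The perturbation just found depends on the neighbourhood $O$. A category argument treats all neighbourhoods at once and gives the second main result.

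\begin{thm}[Loss of determinism]\label{thm: nonunique}
Let $(M,g)$ be a maximal globally hyperbolic vacuum development which has a smooth extension. Then there are a manifold $X\supset M$, a point $q\in\partial M\subseteq X$ and uncountably many smooth causal vacuum metrics on $X$ extending $g$, no two of which are related by an isometry that is defined near $q$ and fixes the points of $M$ in its domain.
\end{thm}
\begin{proof}
By Propositions \ref{prop: extension} and \ref{prop: inheritance}(i), each $g_w$ with $w\in\mathcal B$ is a smooth causal vacuum metric on $X$ which extends $g$. Call $w$ and $w'$ equivalent if there is a local isometry from $G_w$ to $G_{w'}$ which fixes $q$ and whose differential at $q$ is the identity. Since $q\in\partial M$, an isometry as in the statement has these properties by continuity. So it suffices to show that there are uncountably many equivalence classes.

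Let $\exp_w$ be the exponential map of $G_w$ at $q$, and let $O_j\subseteq\R^{n+1}$ be the ball of radius $1/j$ around $0$. The metrics $G_w$ are uniformly $C^2$-close to $\eta$. So there is $j_0$ such that $\exp_w$ embeds $O_{j_0}$ into $V$ for all $w\in\mathcal B$. Isometries commute with exponential maps. Hence the class of a given $w_1\in\mathcal B$ is contained in the union of the sets
\[
\mathcal E_j:=\{w\in\mathcal B\mid\exp_w^*G_w=\exp_{w_1}^*G_{w_1}\text{ on }O_j\},\qquad j\geq j_0.
\]
These are closed in $\mathcal B$ by Proposition \ref{prop: constraints}(iii) and Theorem \ref{thm: cauchy}.

Suppose that some $\mathcal E_j$ has an interior point $w_0$. Choose a ball $O$ around $q$ with $\overline O\subseteq\exp_{w_0}(O_j)$. For every $w\in\mathcal W$ and all small $\sigma$, we then have
\[
G_{w_0+\sigma w}=(\exp_{w_0}\circ\exp_{w_0+\sigma w}^{-1})^*G_{w_0}\quad\text{near }\overline O.
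\]
The derivative of the right hand side at $\sigma=0$ is a Lie derivative of $G_{w_0}$. This contradicts Proposition \ref{prop: radiation}.

So every equivalence class is meagre. As a nonempty open subset of a Fr\'echet space, $\mathcal B$ is a Baire space, and it cannot be covered by countably many classes. Undoing the constant rescaling completes the proof.
\end{proof}

\section{Outlook on the remaining cases}\label{sec: outlook}
We indicate two directions in which the results above give no answer.

\subsection*{Lower regularity}
In four dimensions, Theorem \ref{thm: main} covers all integers $s\geq3$. For instance, a $C^3$-extension yields a vacuum $H^3$-extension. By the $C^2$-statement in Theorem \ref{thm: cauchy}, a $C^4$-extension yields a classical vacuum extension of class $C^2$. We do not know whether every $C^2$-extension yields a vacuum extension of some kind, and the same holds for the class $C^0\cap H^1$. The restriction on $s$ is used in an essential way in Theorem \ref{thm: cauchy} and in Lemma \ref{lem: y}, which rest on the classical energy method.

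\subsection*{The whole horizon}
The patch is attached along a small open piece of the boundary. Its position is selected by Baire's theorem, and its size by a scaling argument. This suffices for questions of inextendibility, where a single new point decides the matter. It does not produce a vacuum metric on a neighbourhood of the entire horizon, since patches at different places need not agree on their overlaps. Theorem \ref{thm: nonunique} shows that no local uniqueness statement can force them to agree, so such an extension would require a global construction.

\end{document}
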